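\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sd}{\mathbb S^d}
\newcommand{\EE}{\mathbb E}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Equal-weight quadrature with arbitrary spectrum]{Equal-weight quadrature with arbitrary spectrum on the torus and on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

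\begin{abstract}
We prove that for any $M$ nonzero integers $n_1,\dots,n_M$ and any $N\ge CM$, where $C$ is an absolute constant, there are unimodular numbers $z_1,\dots,z_N$ with $\sum_jz_j^{n_i}=0$ for all $i$. This answers a question of Kane, and proves his conjecture on designs of linear size for all tori. We also prove the conjecture for each sphere $\Sd$: every rotation invariant space of dimension $D$ is integrated exactly by an equal-weight rule with $N$ nodes whenever $N\ge C_dD$. The theorem of Bondarenko, Radchenko and Viazovska is the case of all polynomials up to a given degree. Exact equal-weight Marcinkiewicz-Zygmund identities for arbitrary frequency sets follow.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sd\subset\RR^{d+1}$, $d\ge1$, be the unit sphere with normalized surface measure $\sigma$, and let $\mathcal H_\ell(\Sd)$ be the space of spherical harmonics of degree $\ell$. For a finite nonempty set $E$ of positive integers we put
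$$V_E:=\bigoplus_{\ell\in E}\mathcal H_\ell(\Sd).$$
Up to the constants, these are all the finite-dimensional rotation invariant spaces of real functions on $\Sd$.

\begin{defn}\label{def1.1}
Points $x_1,\dots,x_N$ of a probability space, not necessarily distinct, form a design for a space $V$ of functions if $\frac1N\sum_{j=1}^Nf(x_j)=\int f$ for all $f\in V$.
\end{defn}

Gr\"ochenig \cite{G} and Li and Wang \cite{LW} showed how Marcinkiewicz-Zygmund (MZ) families lead to least $\ell_q$ approximations and to quadrature rules, which on the sphere and on the ball have optimal order. The errors depend on the condition number $\kappa$ of the family. The best possible situation is that of equal weights and $\kappa=1$, and for even $q$ this is a design problem. The basic question is whether it can be reached with a number of nodes proportional to the number of conditions.

For $E=\{1,\dots,n\}$ the designs for $V_E$ are the spherical designs of \cite{DGS}. Bondarenko, Radchenko and Viazovska \cite{BRV} proved that they exist for all $N\ge C_dn^d$. This was extended to the first eigenfunctions of a compact manifold in \cite{GG}, and an explicit constant for $\mathbb S^2$ was found in \cite{XX}. These proofs put a node in every cell whose diameter is the shortest wavelength. The number of nodes is therefore governed by the largest frequency, and not by the dimension of the space.

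For general $E$, that is, for designs of prescribed harmonic index (see \cite{BOT}), much less is known. Kane \cite{K} proved that $N>D(D-1)$ nodes suffice for every invariant space of mean zero functions of dimension $D>1$ on a path-connected homogeneous space, and conjectured that $O(D)$ nodes suffice. He singled out the circle, where the conjecture says that any $M$ power sums can be made to vanish by $O(M)$ unimodular numbers. Roots of unity do not settle this, since every small integer may divide one of the exponents. Equal-weight MZ inequalities with $O(D)$ nodes are known in great generality for $q\le2$ (see \cite{LT,DK}), but they give no exact formula.

Our main results are the following.

\begin{thm}\label{thm1.2}
There is an absolute constant $C$ such that, for any nonzero integers $n_1,\dots,n_M$ and any integer $N\ge CM$, there exist $z_1,\dots,z_N\in\mathbb C$ with $|z_j|=1$ and
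$$z_1^{n_i}+\dots+z_N^{n_i}=0,\qquad i=1,\dots,M.$$
\end{thm}

\begin{thm}\label{thm1.3}
Let $d\ge2$. There is a constant $C_d$ such that, for any finite set $E$ of positive integers and any integer $N\ge C_d\dim V_E$, the space $V_E$ has a design of $N$ points on $\Sd$.
\end{thm}

For a finite set $Q\subset\ZZ^d$, let $\mathcal T(Q)$ be the span of $e^{ik\cdot x}$, $k\in Q$, on the torus $\mathbb T^d$. Let $\mathcal V_\ell^d$ be the space of orthogonal polynomials of degree $\ell$ on the ball $\mathbb B^d$ for the normalized Chebyshev weight $c(1-|x|^2)^{-1/2}$.

\begin{cor}\label{cor1.4}
\begin{enumerate}[\rm(i)]
\item $\mathcal T(Q)$ has a design of every size $N\ge C\#Q$. The constant does not depend on $d$.
\item Let $q$ be an even integer, and let $Q_q$ be the sum of $q/2$ copies of $Q-Q$. For every $N\ge C\#Q_q$ there are $x_1,\dots,x_N\in\mathbb T^d$ with
$$\frac1N\sum_{j=1}^N|P(x_j)|^q=\|P\|_q^q,\qquad P\in\mathcal T(Q).$$
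The unweighted least $\ell_q$ approximation $L_q(f)\in\mathcal T(Q)$ at these nodes satisfies $\|f-L_q(f)\|_q\le3\inf_{P\in\mathcal T(Q)}\|f-P\|_\infty$.
\item The space $\bigoplus_{\ell\in E}\mathcal V_\ell^d$ has a design on $\mathbb B^d$ of every size $N\ge C_d'\sum_{\ell\in E}\dim\mathcal V_\ell^d$.
\end{enumerate}
\end{cor}

\begin{rem}\label{rem1.5}
The linear order cannot be improved. For $E=\{1,\dots,n\}$, no nonzero polynomial of degree at most $n/2$ vanishes on a design, and so $N\ge c_d\dim V_E$. We do not prove Kane's conjecture for all homogeneous spaces, and our constant for the sphere depends on $d$.
\end{rem}

In the proof, each of the $N$ nodes is at first a pair of points of total weight one. We shrink the pairs scale by scale, and absorb each rounding error exactly by shifting weight inside other pairs. The number of relevant scales is unbounded, so the MZ constants may deteriorate without limit. The main point is that absorption needs only a bound for the Christoffel function, and that the changes of this function can be made summable over all scales. The rounding rests on the signing principle found by Guo, Fang and Lu \cite{GFL} in their proof of the Koml\'os conjecture, in the form due to Karingula and Lovett \cite{KL}.

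We write $A\lesssim B$ if $A\le cB$ with $c$ depending only on $d$, and $A\asymp B$ if also $B\lesssim A$. For $d=1$ such constants are absolute. We put $\br t=1+|t|$, and $\preceq$ is the order of quadratic forms.

Section 2 contains the rounding lemmas and the norms attached to the scales. In Section 3 we deduce the theorems from one lemma on Christoffel functions. That lemma is proved for the circle in Section 4 and for the sphere in Section 5.

\section{Preliminaries}

\subsection{Harmonic analysis on the rotation group}

Let $G=SO(d+1)$ carry a bi-invariant metric and normalized Haar measure. Put $m=\dim G$, and let $|z|$ be the distance from $z$ to the identity. For $d=1$ we take $G=\RR/2\pi\ZZ$. We lift $V_E$ to $G$ and denote its complexification by $V$. We put
$$D=\dim V,\qquad\al=D/N,\qquad T_zf(x)=f(zx).$$
We always assume $\al\le1$. We must find $x_1,\dots,x_N\in G$ with $\sum_jf(x_j)=0$ for all $f\in V$, provided that $\al$ is small.

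For an orthonormal basis $(\xi_a)$ of the Lie algebra, let $X_a$ be the generator of $T_{\exp t\xi_a}$. Put $\Lambda^2=-\sum_aX_a^2$. These operators preserve $V$. We use the standard localization of smooth spectral multipliers (see \cite{GP}). If $\varphi\in C_c^\infty(\RR)$ is fixed, $0<h\lesssim1$, and $Y$ is a product of boundedly many $hX_a$, then
\begin{equation}\label{2.1}
Y\varphi(h^2\Lambda^2)=\int_Gk(z)T_z\,dz,\qquad|k(z)|\lesssim h^{-m}\br{|z|/h}^{-3m}.
\end{equation}

Fix $\eta=1/64$, $s=m+4$, and a large constant $R=R(d)$, to be chosen in Lemma \ref{lem2.6}. Put $h_n=R^{-n}\operatorname{diam}G$. For $n\ge1$ let $\beta_n$ be the uniform distribution on $\{|z|\le h_n/2\}$, and define
$$\rho_n=p_0\delta_1+(1-p_0)\beta_n*\beta_n,\qquad p_0=R^{-10s},\qquad\nu_n=\rho_n*\rho_{n+1}*\cdots.$$
Here $\delta_y$ denotes both the unit mass and the evaluation at $y$. These measures are central, and $\nu_n$ is supported in $\{|z|\le2h_n\}$.

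The density of $\nu_n$ has derivatives of order $k\le2s+3$ bounded by $ch_n^{-m-k}$. Indeed, expand the convolution, and consider the terms in which exactly $i$ factors $p_0\delta_1$ precede the $(k+1)$-st of the other factors. Their total mass is $\lesssim\br i^kp_0^i$. Putting one derivative on each of $k$ factors, we see that they contribute $\lesssim\br i^kp_0^i(R^i/h_n)^{m+k}$, which is summable in $i$.

The operator $U_n=\int T_z\,d\rho_n(z)$ is invertible, and
\begin{equation}\label{2.2}
U_n^{-1}=\int T_z\,d\tilde\rho_n(z),\qquad\tilde\rho_n\text{ central},\qquad\int\br{|z|/h_n}\,d|\tilde\rho_n|\lesssim1.
\end{equation}
To see this, let $U$ be convolution with $\beta_n*\beta_n$, so that $0\preceq U\preceq I$ on $L_2(G)$. Then $U_n^{-1}=\sum_k(1-p_0)^k(I-U)^k$. The kernel of $I-(I-U)^k=\sum_{i<k}(I-U)^iU$ has $L_2$ norm $\lesssim kh_n^{-m/2}$ and is supported in $\{|z|\le kh_n\}$. Its $L_1$ norm is therefore $\lesssim k^{1+m/2}$.

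\subsection{The selection lemma}

For a probability density $p$ we denote by $\|\partial_vp\|_1$ the total variation of its derivative in the direction $v$. All densities below have a finite first moment. The first lemma is due to \cite{GFL,KL}. We recall the argument of \cite{KL}.

\begin{lem}\label{lem2.1}
Let $p$ be a probability density on $\RR^k$ with mean $\bar u$, supported in a closed convex set $\KK$. If $\|\partial_{v_i}p\|_1\le1/10$ for $i=1,\dots,l$, then $\bar u+\sum_i\epsilon_iv_i\in\KK$ for some signs $\epsilon_i=\pm1$.
\end{lem}

\begin{proof}
Approximate the $v_i$ by rational vectors, round $p$ to a fine grid containing them, and truncate. It then suffices to prove the following. If a finitely supported distribution $P$ is at statistical distance at most $1/3$ from each of its shifts by $6v_i$, then its mean plus some signed sum lies in the convex hull of $\supp P$.

We use induction on $l$, in all dimensions at once. Define $P'$ on $\RR^k\times\{0,1\}$ by letting $2P'(x,0)$ and $2P'(x,1)$ be the larger and the smaller of the numbers $P(x\pm3v_l)$. The map $P\mapsto P'$ is monotone, preserves mass and commutes with shifts, so it does not increase the distances to shifts. The mean of $P'$ is $(\bar u,t)$ with $t\ge1/3$. By induction, some $(\bar u+\sum_{i<l}\epsilon_iv_i,t)$ is a convex combination of points of $\supp P'$.

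Move each point $(x,0)$ to a point $x\pm3v_l$ of $\supp P$. This changes the mean by $av_l$ with $|a|\le2$. For the points $(x,1)$ both moves are available, so they can contribute any multiple $a'v_l$ with $|a'|\le1$. Choose $a+a'=\pm1$.
\end{proof}

\begin{lem}\label{lem2.2}
Let $A_1,\dots,A_l\succeq0$, $\sum_iA_i\preceq3I$ and $\tr A_i\le\beta$. There is a density $p$ on $\RR^l$, with mean $\bar u$, such that $\|\partial_ip\|_1\le1/100+4\sqrt\beta$ for all $i$, and $\sum_i(u_i-\bar u_i)A_i\preceq C\sqrt\beta\,I$ on $\supp p$. Here $C$ is absolute.
\end{lem}

\begin{proof}
Put $B_i=\beta^{-1/2}A_i$, $Y=\sum u_iB_i$, $Z=(I-Y)^{-1}$ and $\varsigma=100$. Let $p$ be proportional to $e^{-|u|^2/2\varsigma^2}\det(I-Y)^4$ on $\{Y\prec I\}$. For a unit vector $f$ put $\phi=\br{Zf,f}$. Then
$$\partial_i\phi=\br{B_iZf,Zf}\ge0,\qquad\partial_i^2\phi\le2\tr(B_iZ)\,\partial_i\phi,$$
and $\partial_i\log p=-u_i/\varsigma^2-4\tr(B_iZ)$. The field $p\nabla\phi$ vanishes on the boundary. Integrating its divergence, we get
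$$0\ge\EE\,u\cdot\nabla\phi=\EE\br{(Z^2-Z)f,f}\ge(\EE\phi)^2-\EE\phi.$$
Hence $\EE Z\preceq I$ and $\EE\tr(B_iZ)\le\sqrt\beta$. This gives the bound for $\|\partial_ip\|_1$. Since $\EE\,\partial_i\log p=0$, it also gives $-4\varsigma^2\sqrt\beta\le\bar u_i\le0$. The last assertion now follows from $Y\preceq I$.
\end{proof}

Let $\KK$ be a closed symmetric convex neighborhood of $0$ in a separable real Hilbert space. We say that $\KK$ \emph{tolerates} a set of vectors if any finitely many of them lie in a finite-dimensional subspace carrying an even density $p$, supported in $\KK$, with $\|\partial_vp\|_1\le1/100$ for each of these vectors $v$. By taking product densities, a product of $k$ sets that tolerate the ball of radius $kL$ tolerates the ball of radius $L$.

\begin{lem}\label{lem2.3}
There is an absolute constant $\beta>0$ with the following property. For finitely many $j$, let $v_j$ be a bounded random vector and $A_j\succeq0$ a random matrix on a probability space $\Omega_j$. Suppose that $\KK$ tolerates the set of all values of the $v_j$, that $\tr A_j\le\beta$, and that $\sum_j\EE A_j\preceq2I$. Then there are $\omega_j\in\Omega_j$ with
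$$\sum_j(v_j(\omega_j)-\EE v_j)\in\KK,\qquad\Big\|\sum_j(A_j(\omega_j)-\EE A_j)\Big\|\le\frac1{100}.$$
\end{lem}

\begin{proof}
By the law of large numbers we may replace each $\Omega_j$ by $2^k$ equally likely outcomes, with an arbitrarily small change of the means. Pair the outcomes inside each $\Omega_j$. Keeping one outcome of each pair changes the two sums of means by
$$2^{-k}\sum\pm(v-v')\qquad\text{and}\qquad2^{-k}\sum\pm(A-A').$$
Apply Lemma \ref{lem2.1} to the product of a density on $\KK/2$ and two copies of the density of Lemma \ref{lem2.2} for the matrices $2^{-k}A$. For a pair with indices $i,i'$ use the direction $(v-v',e_i-e_{i'},e_{i'}-e_i)$. We obtain signs for which the first change lies in $2^{-k-1}\KK$ and the second has norm at most $C(2^{-k}\beta)^{1/2}$. Repeat with $k-1,\dots,1$ and add the errors. For small $\beta$ the sums of the matrices stay below $3I$.
\end{proof}

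The matrix part of Lemma \ref{lem2.3} is a form of the theorem of Marcus, Spielman and Srivastava \cite{MSS}. Akbas and Sra \cite{AS} have derived that theorem from \cite{GFL}, also by means of determinantal weights. We need both conclusions at once. Two families of matrices can be treated together by taking direct sums.

\begin{lem}\label{lem2.4}
For any $k\in\mathbb N$ and $L\ge1$ there is $c>0$ with the following property. If finitely many quadratic forms $Q_i\succeq0$ satisfy $\tr Q_i\le c$ and $\sum_i(\tr Q_i)^kQ_i\preceq cI$, then $\{u:\max_iQ_i(u)\le1\}$ tolerates the ball of radius $L$.
\end{lem}

\begin{proof}
The hypotheses pass to subspaces, so we may work in finite dimension. Let $\zeta$ be smooth, convex and nondecreasing, with $\zeta=0$ on $[0,1/4]$ and $\zeta(1)=1$. Put $F_i=(1-\zeta(Q_i))_+^4$. Let $\gamma$ be the centered Gaussian measure with covariance $\varsigma^2I$, $\varsigma=200L$, and let $p$ be the density of $\prod_iF_i\,d\gamma$ after normalization. Where $F_i>0$ we have
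$$-F_i\,\partial_v^2\log F_i\le CQ_i(v)\mathbf 1_{\{Q_i>1/4\}}.$$
The function $H_i=\prod_{l\ne i}F_l$ is even and log-concave. Royen's Gaussian correlation inequality \cite{Ro} says that $\gamma(A\cap B)\ge\gamma(A)\gamma(B)$ for symmetric convex sets. It gives
$$\int_{\{Q_i>1/4\}}H_i\,d\gamma\le\gamma(Q_i>\tfrac14)\int H_i\,d\gamma,\qquad\int F_iH_i\,d\gamma\ge\gamma(Q_i\le\tfrac14)\int H_i\,d\gamma.$$
Also $\gamma(Q_i>1/4)\le C_k(\varsigma^2\tr Q_i)^k\le1/2$ for small $c$. Hence
$$\|\partial_vp\|_1^2\le\int\frac{(\partial_vp)^2}p=-\int p\,\partial_v^2\log p\le\frac{|v|^2}{\varsigma^2}+C_k'\sum_i(\varsigma^2\tr Q_i)^kQ_i(v).$$
For small $c$ and $|v|\le L$ this is at most $10^{-4}$.
\end{proof}

\subsection{Some auxiliary lemmas}

We consider measures $P_n=\sum_{j=1}^NP_{n,j}$ on $G$, where
$$P_{n,j}=(\tfrac12+\theta_{n,j})\delta_{x_{n,j}}+(\tfrac12-\theta_{n,j})\delta_{x'_{n,j}},\qquad|\theta_{n,j}|\le\tfrac1{100}.$$
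We put $\DD_n(f)=\sum_j|f(x_{n,j})-f(x'_{n,j})|^2$.

\begin{defn}\label{def2.5}
The sequence $P_0,\dots,P_n$ is admissible if the following hold for all $k\le n$ and $f\in V$.
\begin{enumerate}[\rm({A}1)]
\item $\dist(x_{k,j},x'_{k,j})\le2h_k$, and $\dist(x_{k,j},x_{k-1,j})\le3h_{k-1}$ if $k\ge1$.
\item $\int f\,dP_k=0$.
\item $\int|f|^2dP_k$ is within a factor $1.1$ of $\int|f|^2d(\rho_k*P_{k-1})$ if $k\ge1$, and of $N\int_G|f|^2$ if $k=0$.
\item $\int|T_zf-f|^2dP_k\le C_0\DD_k(f)$ for $|z|\le10h_k$.
\end{enumerate}
\end{defn}

The constant $C_0=C_0(d)$ is fixed in Section 3, which is the only place where (A4) is used. For an admissible sequence we define
$$\mu_n=\nu_{n+1}*P_n,\qquad\br{f,g}_n=\int f\bar g\,d\mu_n,\qquad\Delta_n=\mu_{n+1}-\mu_n.$$
We use $\|\cdot\|_n$ for the corresponding norms of functions, functionals and operators on $V$. The Riesz vector of a functional $\lambda$ is denoted by $g_n[\lambda]$, so that $\lambda(f)=\br{f,g_n[\lambda]}_n$. Let $B_{n,j}$ be the ball of radius $10h_n$ about $x_{n,j}$, and put
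$$\gamma_n(y)=\min_j\br{\dist(y,x_{n,j})/h_n}^m.$$
By (A1) we have $\gamma_k\lesssim\gamma_n$ for $k\le n$.

\begin{lem}\label{lem2.6}
If $R$ is large enough, every admissible sequence has the following properties, where $h=h_n$.
\begin{enumerate}[\rm(i)]
\item $\|f\|_n^2\asymp\int|f|^2dP_n$ and $\|T_z\|_n\lesssim\br{|z|/h}^\eta$. For $k\le n$, the norms $\|\cdot\|_k$ and $\|\cdot\|_n$ agree within a factor $cR^{\eta(n-k)}$.
\item $h^{-m}\sum_j\int_{B_{n,j}}|f|^2+h^{-m}\int_G|f|^2\gamma_n^{-2}\lesssim\|f\|_n^2$.
\item Let $b\in\RR$ and $k\le8$, and let $Y$ range over the products of at most $k$ operators $hX_a-ib$. Then $\max_Y\|Yg_n[\lambda]\|_n\lesssim\max_Y\|\lambda Y\|_n$.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that $\int|T_zf|^2dP_n\le2\int|f|^2dP_n$ for $|z|\le2h_{n+1}$. For $n=0$ this follows from (A3). If it holds for $n-1$, then $q(u)=\int|T_uf|^2dP_{n-1}$ is within a factor $2$ of $q(1)$ for $|u|\le2h_n$. The statistical distance between $\rho_n$ and its translate by $z$ is at most $p_0+c/R$, with $c$ independent of $R$. So for large $R$ we have $\int q(zu)\,d\rho_n(u)\le1.1\int q\,d\rho_n$. Now (A3) proves the claim, since $1.1^3<2$.

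It follows that the quadratic forms of $P_n$ and $P_{n-1}$ agree within a factor $2.2$, and we take $R^\eta\ge2.2$. By iteration, $\|T_z\|_k\lesssim1$ for $|z|\le h_k$. Passing from level $k$ to level $n$ gives (i). Part (ii) follows by integrating $\sum_j|f(zx_{n,j})|^2\lesssim\br{|z|/h}^{2\eta}\|f\|_n^2$ against $h^{-m}\br{|z|/h}^{-2m}$.

For $Y=hX_a-ib$ and a smooth measure $\tau$ we have
$$\int(Yf)\bar g\,d\tau=-\int f\,\overline{Yg}\,d\tau-\int f\bar g\,d(hX_a\tau).$$
By (ii) and the smoothness of $\nu_{n+1}$, the normalized derivatives of $\mu_n$ define bounded forms on $V$. So if $g=g_n[\lambda]$, then $\lambda(Y_1\cdots Y_kf)$ differs from $\pm\br{f,Y_k\cdots Y_1g}_n$ by at most $c\|f\|_n\max\|Y'g\|_n$, where $Y'$ ranges over shorter products. Induction on $k$ gives (iii).
\end{proof}

We record how Riesz vectors change from one level to the next. Let $g=g_n[\lambda]$ and $u=g_{n+1}[\lambda]-g$, and define $g',u'$ in the same way from $\lambda'$. A direct computation gives
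\begin{equation}\label{2.3}
\begin{gathered}
\br{f,u}_{n+1}=-\int f\bar g\,d\Delta_n,\\
\br{g+u,g'+u'}_{n+1}=\br{g,g'}_n-\int g\,\overline{g'}\,d\Delta_n+\br{u,u'}_{n+1}.
\end{gathered}
\end{equation}
The same formulas hold inside any subspace of $V$.

Fix $n$ and write $h=h_n$. Let $\MM_n$ be the Hilbert space of tuples $\tau=(\tau_j)_{j\le N}$ of real functions with $\supp\tau_j\subset B_{n,j}$ and
$$\|\tau\|^2=h^{-m}\sum_j\int_G|(I+h^2\Lambda^2)^s\tau_j|^2<\infty.$$
We write $d\tau=h^{-m}\sum_j\tau_j(y)\,dy$. We say that $\Delta_n$ is \emph{controlled} by $\KK\subset\MM_n$ if there are $\Delta^1,\dots,\Delta^m\in\MM_n$ such that
\begin{equation}\label{2.4}
\int F\,d\Delta_n=\sum_a\int hX_aF\,d\Delta^a\qquad\text{for all smooth }F,
\end{equation}
and $Y\Delta^a\in\KK$ for every product $Y$ of at most three operators $hX_b$.

A \emph{test family} with parameters $(h',\varepsilon,\Omega)$, where $h'\le h$, is a continuous family of linear maps $\Phi_y:\MM_n\to V^*$, $y\in G$, such that
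\begin{gather}
\|\Phi_y\tau\|_n\lesssim h'^{-m}\int_G\br{\dist(y,y')/h'}^{-3m}\|\Phi_{y'}\tau\|_n\,dy',\label{2.5}\\
\|\Phi_y\|_{HS}^2\lesssim\varepsilon\gamma_n(y)^2,\qquad h^{-m}\int_G\|\Phi_y\tau\|_n^2\,\gamma_n(y)^{-2}dy\lesssim\Omega\|\tau\|^2.\label{2.6}
\end{gather}

\begin{lem}\label{lem2.7}
Let $\epsilon_0>0$ and $L\ge1$. Consider finitely many test families with
$$\max\varepsilon\lesssim\al^{1/2},\qquad\sum\varepsilon^{8m+1}\,\Omega\,(h/h')^m\lesssim\al.$$
Let $\KK$ be the set of $\tau$ with $\|\Phi_y\tau\|_n\le\epsilon_0\gamma_n(y)$ for all these families and all $y$. If $\al\le\al(d,\epsilon_0,L)$, then $\KK$ tolerates the ball of radius $L$.
\end{lem}

\begin{proof}
For each family, partition $G$ into the Voronoi cells $B$ of a maximal $h'$-separated set, and put
$$Q_B(\tau)=C\epsilon_0^{-2}h'^{-m}\int_B\|\Phi_y\tau\|_n^2\,\gamma_n(y)^{-2}dy.$$
If $C=C(d)$ is large, then \eqref{2.5} shows that the inequalities $Q_B\le1$ imply $\tau\in\KK$. By \eqref{2.6} we have $\tr Q_B\lesssim\epsilon_0^{-2}\varepsilon$ and $\sum_BQ_B\preceq c\epsilon_0^{-2}\Omega(h/h')^mI$. Apply Lemma \ref{lem2.4} with $k=8m+1$.
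\end{proof}

For an operator $A$ on $V$ put $[A]=\sup\{\|\delta_yA\|_n:y\in\bigcup_jB_{n,j}\}$.

\begin{lem}\label{lem2.8}
Let $A,B$ be operators on $V$, let $K_y=g_n[\delta_y]$, and let $(\Phi_y\tau)(f)=\int(Af)\overline{BK_y}\,d\tau$. Then $\|\Phi_y\|_{HS}\lesssim[A]\,\|BK_y\|_n$, and the second inequality in \eqref{2.6} holds with
$$\Omega^{1/2}=\min\{[A]\,\|B\|_n,\ \|A\|_n[B]\}.$$
Both bounds remain true if $s$ is replaced by $0$ in the norm of $\MM_n$.
\end{lem}

\begin{proof}
It suffices to treat $s=0$. Then $\Phi_y$ is an integral operator, and
$$\|\Phi_y\|_{HS}^2=h^{-m}\sum_j\int_{B_{n,j}}\|\delta_xA\|_n^2\,|BK_y(x)|^2dx\lesssim[A]^2\|BK_y\|_n^2$$
by Lemma \ref{lem2.6}(ii). By the same lemma, the integral in \eqref{2.6} is at most a constant times the squared Hilbert-Schmidt norm of the form $\int(Af)\overline{Bg}\,d\tau$. Let $(e_i)$ be an orthonormal basis of $V$. The Cauchy-Schwarz inequality bounds this squared norm by
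$$c\|B\|_n^2\sum_ih^{-m}\sum_j\int|Ae_i|^2\tau_j^2\lesssim\|B\|_n^2[A]^2\|\tau\|^2.$$
The roles of $A$ and $B$ can be exchanged.
\end{proof}

\section{Proofs of Theorems \ref{thm1.2} and \ref{thm1.3}}

Both theorems follow from the next lemma. It involves a condition $(E_n)$ on the increment $\Delta_n$, which is stated in Section 4 for $d=1$ and in Section 5 for $d\ge2$.

\begin{lem}\label{lem3.1}
Let $P_0,\dots,P_n$ be admissible, and let $(E_k)$ hold for all $k<n$.
\begin{enumerate}[\rm(i)]
\item $|f(y)|^2\lesssim\al\,\gamma_n(y)^2\|f\|_n^2$ for all $f\in V$ and $y\in G$.
\item Let $L\ge1$ and $\al\le\al(d,L)$. There is a set $\KK\subset\MM_n$ that tolerates the ball of radius $L$, such that $(E_n)$ holds whenever $\Delta_n$ is controlled by $\KK$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorems \ref{thm1.2} and \ref{thm1.3}]
Let $\al$ be small. We construct an infinite admissible sequence satisfying all the conditions $(E_n)$. By (A1), $x_{n,j}$ and $x'_{n,j}$ then converge to a common point $x_j$, and (A2) gives $\sum_jf(x_j)=0$ for $f\in V$. This proves Theorem \ref{thm1.3}. For $d=1$ and $E=\{|n_1|,\dots,|n_M|\}$ it proves Theorem \ref{thm1.2}. In this proof it is enough to consider real $f\in V$.

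\emph{Step 1: the measure $P_0$.} Split the indices into sets $A$ and $B$ whose sizes differ by at most one. Consider the zonoid $Z=\{\int\phi(y)\delta_y\,dy:|\phi|\le1\}\subset V^*$. The use of its volume is suggested by \cite{RR}. Let $p$ be the uniform density on $Z$. Then
$$\|\partial_{\delta_y}p\|_1=\frac d{dt}\Big|_{t=0+}\log\vol(Z+t[-\delta_y,\delta_y]).$$
By invariance this number does not depend on $y$. By the linearity of mixed volumes, its mean over $y$ is $\frac d{dt}|_{t=0}\log\vol(Z+tZ)=D$. So $100DZ$ tolerates all vectors $(\delta_x+\delta_{x'})/2$.

For $j\in A$ let $x,x'$ be independent and uniform on $G$. Apply Lemma \ref{lem2.3} to these vectors and to the forms $\frac12(f(x)^2+f(x')^2)$ and $(f(x)-f(x'))^2$, taken relative to $N\int f^2$. Their traces are $\lesssim\al$, because $f(x)^2\le D\int f^2$. We obtain pairs with
$$\sum_{j\in A}\tfrac12(\delta_{x_j}+\delta_{x_j'})=\int\phi(y)\delta_y\,dy\ \text{ on }V,\qquad\sum_{j\in A}(f(x_j)-f(x_j'))^2\ge\frac N2\int f^2,$$
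where $|\phi|\le200D$ and $\int\phi=0$.

For $j\in B$ let $x,x'$ be independent with density $1-\phi/\#B$. The expected total measure then annihilates $V$. By the last inequality, each centered functional $\frac12(\delta_x+\delta_{x'})-\EE\delta_x$ equals $-\sum_{l\in A}\theta_l(\delta_{x_l}-\delta_{x'_l})$ on $V$ for some $\theta$ with $|\theta|^2\lesssim\al$. We take the solution $\theta$ of least Euclidean norm, which depends linearly on the functional. By Lemma \ref{lem2.4}, after rescaling by $\al^{-1/2}$, the cube $\{\max|\theta_l|\le1/100\}$ tolerates these vectors. A second application of Lemma \ref{lem2.3} gives the pairs in $B$ and the numbers $\theta_{0,l}$, $l\in A$. The resulting $P_0$ satisfies (A1)--(A4).

\emph{Step 2: splitting.} Suppose that $P_0,\dots,P_n$ have been constructed. Write $h=h_n$, $\rho=\rho_{n+1}$ and $U=U_{n+1}$. Lemma \ref{lem3.1}(i) and (A4) show that
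\begin{equation}\label{3.1}
f(y)^2\lesssim\al\|f\|_n^2,\qquad(f(y)-f(x_{n,j}))^2\lesssim\al\DD_n(f),\qquad y\in B_{n,j}.
\end{equation}
The operator $U^{-1}$ commutes with translations, and it is bounded by \eqref{2.2}. So the second bound in \eqref{3.1} also holds with $U^{-1}f$ in place of $f$ on its left side.

By \eqref{3.1} and Lemma \ref{lem2.3}, we can split the indices into new sets $A$ and $B$, each carrying at least one third of the form $\int f^2dP_n$ and one third of $\DD_n$. Put
$$\bar\DD(f)=\iiint(f(ux)-f(u'x))^2\,dP_n(x)\,d\rho(u)\,d\rho(u').$$
The function $q(z)=\|T_zf-f\|_n$ satisfies $q(zz')\lesssim q(z)+q(z')$ for $|z'|\lesssim h$. Moreover $\bar\DD(f)\asymp\EE\,q(uu'^{-1})^2$, and the law of $uu'^{-1}$ dominates $ch^{-m}dz$ on $\{|z|\le h_{n+1}/4\}$. Averaging over factorizations of $z$, and then iterating, we get
\begin{equation}\label{3.2}
\|T_zf-f\|_n^2\lesssim\bar\DD(f),\qquad|z|\le h.
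\end{equation}

\emph{Step 3: refining the pairs in $A$.} For $j\in A$ choose $x$ with law $P_{n,j}$ and $u,u'$ with law $\rho$, independently. Put $P_j'=\frac12(\delta_{ux}+\delta_{u'x})$ and $e_j=P_j'-\rho*P_{n,j}$. The random measure $e_j$ has expectation zero and total mass zero. By Step 2, $|e_j(U^{-1}f)|^2\lesssim\al\DD_n(f)$. Hence there is $\theta\in\RR^B$, linear in $e_j$, with $|\theta|^2\lesssim\al$ and such that
\begin{equation}\label{3.3}
e_j+\sum_{l\in B}\theta_l\,\rho*(\delta_{x_{n,l}}-\delta_{x'_{n,l}})
\end{equation}
annihilates $V$.

Each term of \eqref{3.3} is a measure of mass zero supported within $5h$ of its point $x_{n,j}$ or $x_{n,l}$. Integrate along geodesics from that point, and then convolve with $\nu_{n+2}$. This represents the convolution of \eqref{3.3} with $\nu_{n+2}$ in the form \eqref{2.4}. The elements $\Delta^a$ are linear in $e_j$, and $\|Y\Delta^a\|\lesssim1$ for all products $Y$ of at most three $hX_b$.

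Let $v_j$ consist of $\al^{-1/2}\theta$ and all these $Y\Delta^a$. Then $|v_j|\lesssim1$ and $\EE v_j=0$. Take $\KK$ from Lemma \ref{lem3.1}(ii) with $L=L(d)$ large. Apply Lemma \ref{lem2.3} to the $v_j$, with the product of the rescaled cube and copies of $\KK/2$. For the matrices take $\int f^2dP_j'$ relative to $\int f^2d(\rho*P_n)$, and $(f(ux)-f(u'x))^2$ relative to $\bar\DD$. Their traces are $\lesssim\al$ by \eqref{3.1} and \eqref{3.2}.

We obtain new pairs for $A$, whose difference form is at least $\bar\DD/4$. We also obtain probability measures $\tilde P_l$, $l\in B$, whose weights differ from those of $P_{n,l}$ by at most $1/100$. The measure $\sum_AP_j'+\sum_B\rho*\tilde P_l$ annihilates $V$.

\emph{Step 4: refining the pairs in $B$.} Repeat Step 3 for $l\in B$, with $x$ drawn from $\tilde P_l$ and with the same $\KK$. This time we absorb $e_l=P'_l-\rho*\tilde P_l$ directly by shifting weight in the new pairs of $A$. This is possible with $|\theta|^2\lesssim\al$, since $|e_l(f)|^2\lesssim\al\bar\DD(f)$ by \eqref{3.1} and \eqref{3.2}.

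Let $P_{n+1}$ be the resulting measure. Conditions (A1) and (A2) hold by construction. The two selections and the two shifts of weight change the form $\int f^2d(\rho*P_n)$ by a relative amount less than $0.07$, which gives (A3). We have $\DD_{n+1}\ge\bar\DD/4$. So \eqref{3.2} gives (A4) with a constant that does not depend on $C_0$, and this fixes $C_0$. Finally, $\Delta_n=\nu_{n+2}*(P_{n+1}-\rho*P_n)$ is the sum of the contributions of Steps 3 and 4. It is therefore controlled by $\KK$, and $(E_n)$ holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.4}]
For (i), choose $v\in\ZZ^d$ with $k\cdot v\ne0$ for all $k\in Q\setminus\{0\}$. Apply Theorem \ref{thm1.2} to these integers, and take $x_j=(\arg z_j)v$. The identity in (ii) follows since $|P|^q\in\mathcal T(Q_q)$. It implies $\|P-L_q(f)\|_q\le2\|f-P\|_\infty$ for all $P\in\mathcal T(Q)$. For (iii), the projection $\Sd\to\mathbb B^d$ carries $\sigma$ to the Chebyshev measure and lifts $\mathcal V_\ell^d$ into $\mathcal H_\ell(\Sd)$. It remains to note that $\dim\mathcal H_\ell(\Sd)\le2\dim\mathcal V_\ell^d$.
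\end{proof}

\section{The Christoffel function on the circle}

In this section we prove Lemma \ref{lem3.1} for $d=1$. Now $V$ is spanned by $e^{i\kappa x}$, $\kappa\in S:=E\cup(-E)$. We put $\Lambda=-i\,d/dx$, and we identify a function $\varphi$ on $\RR$ with the operator $\varphi(\Lambda)$.

An \emph{$n$-bump at $c$} is a function $\varphi_0(h_n\kappa-c)$, where $\varphi_0$ lies in a bounded subset of $C_c^\infty(\RR)$. Only finitely many such subsets occur. An $n$-bump has the form $\int T_z\,k(z)dz$ with $|k(z)|\lesssim h_n^{-1}\br{z/h_n}^{-3}$.

Fix a smooth $\psi$ supported in $[-1,1]$ with $\sum_{b\in\ZZ}\psi(t-b)=1$. Put
$$\psi_{n,b}(\kappa)=\psi(h_n\kappa-b),\qquad W_{n,b}=I-i(h_n\Lambda-b),\qquad g_{n,b,y}=g_n[\delta_y\psi_{n,b}].$$
We have $W_{n,b}^{-1}=\int_0^\infty e^{-u}e^{-ibu}T_{h_nu}\,du$. So the vectors $W_{n,b}^{-1}f$ are Fourier coefficients of the periodization of $u\mapsto e^{-u}T_{h_nu}f$, $u>0$. Parseval's identity gives the first of the bounds
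\begin{equation}\label{4.1}
\sum_b\|W_{n,b}^{-1}f\|_n^2\lesssim\|f\|_n^2,\qquad\|W_{n,b}^{-1}W_{n,b'}^{-1}\|_n\lesssim\br{b-b'}^{-1}.
\end{equation}
The second is the resolvent identity.

Put $w_{n,b}(\kappa)=\br{h_n\kappa-b}^{-2}$ and $r_n(\kappa,\omega)=\min\{1,h_n|\kappa-\omega|\}^{1/2}$. Define
$$a_{n,b}=\frac1N\sum_{\kappa\in S}w_{n,b}(\kappa),\qquad t_{n,b}(\omega)=\frac1N\sum_{\kappa\in S}w_{n,b}(\kappa)r_n(\kappa,\omega).$$
We allow $\omega=\infty$, so that $t_{n,b}(\infty)=a_{n,b}$. Let $\omega_{n,b}\in\RR$ minimize $t_{n,b}(\omega)$, let $t_{n,b}>0$ be the minimum, and put $e_{n,b}=a_{n,b}^{1/4}t_{n,b}$. Thus $a_{n,b}$ is the mass of $S$ near the window $b$, and $t_{n,b}$ is what remains when one tight cluster is disregarded. We have $\sum_ba_{n,b}\lesssim\al$. Replacing $b$ by $b'$ changes $a_{n,b}$, $t_{n,b}(\omega)$ and $t_{n,b}$ by a factor at most $\br{b-b'}^2$.

Condition $(E_n)$ requires that, for all $b,b',y,y'$ and $f\in V$,
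\begin{align}
\Big|\int(W_{n,b}^3f)\,\overline{g_{n,b,y}}\,d\Delta_n\Big|&\le e_{n,b}^{1/2}\gamma_n(y)\|f\|_n,\label{4.2}\\
\Big|\int g_{n,b',y'}\,\overline{g_{n,b,y}}\,d\Delta_n\Big|&\le\br{b-b'}^{-2}(e_{n,b}+e_{n,b'})\gamma_n(y)\gamma_n(y').\label{4.3}
\end{align}
These errors are summable over all scales, whatever the set $S$.

\begin{lem}\label{lem4.1}
Let $\varphi$ be an $n$-bump at $c$, and let $\dist(\omega,\supp\varphi)\ge c_0/h_n$ with $c_0\asymp1$. Let $J_k$ be the set of $b$ with $\varphi\psi_{k,b}\not\equiv0$. Then
$$\sum_{k<n}\sum_{b\in J_k}e_{k,b}\lesssim t_{n,c}(\omega).$$
\end{lem}

\begin{proof}
Averaging $t_{k,b}(\kappa')$ over $\kappa'\in S$ with the weights $w_{k,b}(\kappa')$, we get
$$e_{k,b}\le2a_{k,b}^{-3/4}N^{-2}\sum_{|\kappa'-\omega|\le|\kappa-\omega|}w_{k,b}(\kappa)w_{k,b}(\kappa')r_k(\kappa,\kappa').$$
For $\omega=\infty$ the sum is over all pairs in $S$. We show that the total contribution of a fixed $\kappa$ is $\lesssim N^{-1}w_{n,c}(\kappa)r_n(\kappa,\omega)$.

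First let $\dist(\kappa,\supp\varphi)>c_0/2h_n$. Then
$$\sum_{b\in J_k}w_{k,b}(\kappa)\lesssim R^{k-n}w_{n,c}(\kappa),\qquad r_k(\kappa,\kappa')\lesssim R^{(n-k)/2}r_n(\kappa,\omega).$$
The sum over $\kappa'$ leaves the factor $a_{k,b}^{1/4}\le1$, and the sum over $k$ is geometric.

Now let $\dist(\kappa,\supp\varphi)\le c_0/2h_n$, so that $w_{n,c}(\kappa)r_n(\kappa,\omega)\asymp1$. List $S$ by increasing distance from $\kappa$. Let $\kappa'\ne\kappa$ be the $l$-th element, and put $\delta=|\kappa-\kappa'|$. Let $w_-$ and $w_+$ be the smaller and the larger of $w_{k,b}(\kappa)$ and $w_{k,b}(\kappa')$. Then $a_{k,b}\gtrsim lw_-/N$, $w_-\lesssim\br{h_k\delta}^{-2}$ and $\sum_bw_+\lesssim1$. So the pair $(\kappa,\kappa')$ contributes at most
$$cN^{-2}(N/l)^{3/4}\sum_k\br{h_k\delta}^{-1/2}\min\{1,h_k\delta\}^{1/2}\lesssim N^{-2}(N/l)^{3/4}.$$
The sum over $l\le D$ is $\lesssim\al^{1/4}/N$.
\end{proof}

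We need a half derivative centered at a frequency $\omega\in\RR$. Put $J=W_{n,h_n\omega}^{-1}$ and
$$\Theta=\Theta_{n,\omega}=(I-J)^{1/2}=\sum_{l\ge1}c_l(I-J^l),\qquad0<c_l\asymp l^{-3/2}.$$
Its symbol satisfies $|\Theta(\kappa)|^2\le h_n|\kappa-\omega|$. The operator $J^l$ is the average of $e^{-i\omega h_nu}T_{h_nu}$ for a Gamma distribution with mean $l$. Hence
$$\|(I-J^l)f\|_n\lesssim l^\eta\min\{\|f\|_n,\ l\|h_n(\Lambda-\omega)f\|_n\}.$$
So $\|\Theta\|_n\lesssim1$. Summing over $l$ and comparing the levels $k\le n$, we also get
\begin{equation}\label{4.4}
\|\Theta f\|_n\lesssim R^{-(1/2-2\eta)(n-k)}\big(\|f\|_k+\|h_k(\Lambda-\omega)f\|_k\big).
\end{equation}
The same estimate holds for functionals.

\begin{lem}\label{lem4.2}
Assume $(E_k)$ for $k<n$. Let $\varphi$ be an $n$-bump at $c$, and put $\lambda=\delta_y\varphi$.
\begin{enumerate}[\rm(i)]
\item If $\dist(\omega,\supp\varphi)\gtrsim1/h_n$, then $\|\lambda\|_n^2\lesssim t_{n,c}(\omega)\gamma_n(y)^2$. In particular, $\|\lambda\|_n^2\lesssim a_{n,c}\gamma_n(y)^2$.
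\item For every $\omega\in\RR$, $\|\lambda\Theta_{n,\omega}\|_n^2+\|\Theta_{n,\omega}g_n[\lambda]\|_n^2\lesssim t_{n,c}(\omega)\gamma_n(y)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit the factors $\gamma_n(y)$.

(i) By (A3), $\|\lambda\|_0^2\lesssim N^{-1}\sum_{\kappa\in S}|\varphi(\kappa)|^2\lesssim t_{n,c}(\omega)$. For $k<n$, the vector $g=g_k[\lambda]$ is the sum over $b\in J_k$ of averages of the vectors $g_{k,b,y+z}$, taken against the conjugate kernel of $\varphi$. So \eqref{4.2} and \eqref{4.1} give
$$\Big|\int f\bar g\,d\Delta_k\Big|\lesssim\sum_{b\in J_k}e_{k,b}^{1/2}\|W_{k,b}^{-3}f\|_k\lesssim\Big(\sum_{b\in J_k}e_{k,b}\Big)^{1/2}\|f\|_k,$$
and \eqref{4.3} gives $|\int|g|^2d\Delta_k|\lesssim\sum_{b\in J_k}e_{k,b}$. By \eqref{2.3},
$$\|\lambda\|_{k+1}^2\le\|\lambda\|_k^2+C\sum_{b\in J_k}e_{k,b}.$$
Now use Lemma \ref{lem4.1}.

(ii) By (i) we may assume $|h_n\omega-c|\lesssim1$. Let $b_k$ be an integer nearest to $h_k\omega$, and put $t_k=t_{k,b_k}(\omega)$. Then $t_k\lesssim R^{(n-k)/2}t_{n,c}(\omega)$. Fix $\chi\in C_c^\infty(\RR)$ equal to $1$ on $[-1,1]$. Put $\lambda_k=\lambda\,\chi(h_k(\Lambda-\omega))$ for $k<n$, and $\lambda_n=\lambda$. Then
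$$g_n[\lambda]=g_0[\lambda_0]+\sum_{k=1}^n\Big(g_k[\lambda_k-\lambda_{k-1}]+\big(g_k[\lambda_{k-1}]-g_{k-1}[\lambda_{k-1}]\big)\Big).$$

The $k$-th summand is the sum of the Riesz vectors, at level $k$, of two functionals $\Psi$. Both satisfy $\|\Psi\|_k+\|\Psi\,h_k(\Lambda-\omega)\|_k\lesssim t_k^{1/2}$. For $\Psi=\lambda_k-\lambda_{k-1}$ this is part (i) at level $k$. For the other it follows from \eqref{2.3} and \eqref{4.2}, since only $O(1)$ windows near $\omega$ occur. By Lemma \ref{lem2.6}(iii), the Riesz vectors satisfy the same bound. So by \eqref{4.4}, the $k$-th terms of $\Theta g_n[\lambda]$ and of $\lambda\Theta=\lambda_0\Theta+\sum_k(\lambda_k-\lambda_{k-1})\Theta$ have norm
$$\lesssim R^{-(1/2-2\eta)(n-k)}t_k^{1/2}\lesssim R^{-(n-k)/8}t_{n,c}(\omega)^{1/2}.$$

It remains to treat $\lambda_0$, which involves $O(1)$ frequencies near $\omega$. By (A3) and Lemma \ref{lem2.6}(iii), the Fourier coefficients of $g_0[\lambda_0]$ are $\lesssim N^{-1}\br{\kappa-\omega}^{-2}$. Parseval's identity gives $\|\lambda_0\Theta\|_0^2+\|\Theta g_0[\lambda_0]\|_0^2\lesssim R^{-n}t_0$. After passing to level $n$, we obtain the last display for $k=0$ as well.
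\end{proof}

\begin{proof}[Proof of Lemma \ref{lem3.1} for $d=1$]
We drop the index $n$. Since $f(y)=\sum_b\delta_y\psi_bW_b(W_b^{-1}f)$, part (i) follows from Lemma \ref{lem4.2}(i), \eqref{4.1} and $\sum_ba_b\lesssim\al$.

We turn to (ii). Only the finitely many $b$ with $\psi_b\ne0$ on $V$ matter. Lemmas \ref{lem2.6}(iii) and \ref{lem4.2}(i) give $\|W_b^8\psi_b^*\|\lesssim1$ and
\begin{equation}\label{4.5}
\|W_b^8g_{b,y}\|\lesssim t_b(\omega)^{1/2}\gamma(y)\qquad\text{if }|h\omega-b|\ge2\text{ or }\omega=\infty.
\end{equation}
Let $\omega=\omega_{b'}$ for some $|b'-b|\le4$, so that $t_b(\omega)\asymp t_b$. Put $\Theta=\Theta_{n,\omega}$. For $(H,H')=(\Theta,I)$ and for $(H,H')=(I,\Theta^2)$ define
$$(\Phi_y\tau)(f)=a_b^{-1/4}t_b^{-1/2}\int(HW_b^3f)\,\overline{H'g_{b,y}}\,d\tau.$$
We claim that these are test families with parameters $(h,a_b^{1/2},a_b^{-1/2})$. Property \eqref{2.5} holds because $\psi_b$ is unchanged by multiplication by a wider bump.

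To prove \eqref{2.6}, put $A_c=HW_b^3\psi_c$ and $B_{c'}=H'\psi_{c'}\psi_b^*$, and recall that $g_{b,y}=\psi_b^*K_y$. The product $F=(A_cf)\overline{B_{c'}K_y}$ has its spectrum within $2/h$ of $(c-c')/h$. Hence $F=(I+h^2\Lambda^2)^4\br{c-c'}^{-8}\varphi F$ for a bump $\varphi$. Move $(I+h^2\Lambda^2)^4$ onto $\tau$, write $\varphi$ as an average of translations, and apply Lemma \ref{lem2.8}. We see that it suffices to show
\begin{align}
\sum_{c,c'}\br{c-c'}^{-8}[A_c]\,\|H'\psi_{c'}g_{b,y}\|&\lesssim(a_bt_b)^{1/2}\gamma(y),\label{4.6}\\
\sum_{c,c'}\br{c-c'}^{-8}\min\{[A_c]\|B_{c'}\|,\|A_c\|[B_{c'}]\}&\lesssim t_b^{1/2}.\label{4.7}
\end{align}
Note that $\sum_{c,c'}\br{c-c'}^{-8}\br{c-b}^4\br{c'-b}^{-7}\lesssim1$. We always have $\|A_c\|\lesssim\br{c-b}^3$, $\|B_{c'}\|\lesssim\br{c'-b}^{-8}$, and
\begin{equation}\label{4.8}
[A_c]\lesssim\br{c-b}^4a_b^{1/2},\qquad\|H'\psi_{c'}g_{b,y}\|\lesssim\br{c'-b}^{-8}a_b^{1/2}\gamma(y).
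\end{equation}

If $H=\Theta$, Lemma \ref{lem4.2}(ii) allows us to replace $a_b$ by $t_b$ in the first bound of \eqref{4.8}. This gives \eqref{4.6} and \eqref{4.7}.

If $H'=\Theta^2$, the same lemma gives $[B_{c'}]\lesssim\br{c'-b}^{-7}t_b^{1/2}$, and \eqref{4.7} follows. For \eqref{4.6}, we can replace $a_b$ by $t_b$ in the first bound of \eqref{4.8} when $|h\omega-c|\ge2$, and in the second when $|h\omega-b|\ge2$. In the remaining terms $|c-b|\le4$, and we use $\|\Theta g_{b,y}\|\lesssim t_b^{1/2}\gamma(y)$. The claim is proved.

Since $\sum_ba_b\lesssim\al$, Lemma \ref{lem2.7} applies. Let $\KK$ be the set it provides, with $\epsilon_0$ a small absolute constant, and let $\Delta_n$ be controlled by $\KK$. For $f,g\in V$ put $F=\Theta^2f$ and $\Gamma=\Theta^2g$. The functions $f_0=Jf=f-F$ and $g_0=Jg=g-\Gamma$ satisfy $h(f_0\bar g_0)'=-F\bar g_0-f_0\bar\Gamma$. So \eqref{2.4} gives
\begin{equation}\label{4.9}
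\int f\bar g\,d\Delta_n=\int(F\bar g+f\bar\Gamma-F\bar\Gamma)\,d\Delta_n-\int(F\bar g+f\bar\Gamma-2F\bar\Gamma)\,d\Delta^1.
\end{equation}
Both $\Delta^1$ and $\Delta_n=-h(\Delta^1)'$ belong to $\KK$. We omit the factors $\gamma(y)$ and $\gamma(y')$. Each term of \eqref{4.9} is bounded by one of our test families, so
\begin{equation}\label{4.10}
\Big|\int(W_b^3f)\,\overline{g_{b,y}}\,d\Delta_n\Big|\lesssim\epsilon_0a_b^{1/4}t_b^{1/2}\|f\|.
\end{equation}
This implies \eqref{4.2}.

For \eqref{4.3} take $\omega=\omega_b$, and distinguish three cases.

If $|h\omega-b'|\ge2$, then \eqref{4.1} and \eqref{4.5} give
$$\|W_b^{-3}g_{b',y'}\|\lesssim\br{b-b'}^{-3}t_{b'}(\omega)^{1/2}\lesssim\br{b-b'}^{-2}t_b^{1/2},$$
and we use \eqref{4.10} for $b$.

If $|h\omega-b|\ge2$, then in the same way $\|W_{b'}^{-3}g_{b,y}\|\lesssim\br{b-b'}^{-2}t_{b'}^{1/2}$, and we use \eqref{4.10} for $b'$.

Otherwise $|b-b'|\le4$. Apply \eqref{4.9} with $f=g_{b',y'}$ and $g=g_{b,y}$. The test families for $b$ and $b'$ bound each term by
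$$c\epsilon_0a_b^{1/4}t_b^{1/2}(\|\Theta f\|+\|\Theta g\|).$$
By Lemma \ref{lem4.2}(ii) this is $\lesssim\epsilon_0e_b$.

In all three cases \eqref{4.3} holds when $\epsilon_0$ is small.
\end{proof}

\section{The Christoffel function on the sphere}

In this section we prove Lemma \ref{lem3.1} for $d\ge2$. The decay of zonal harmonics now replaces Lemma \ref{lem4.1}.

Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $\chi_k=\chi(h_k^2\Lambda^2)$, $\varphi_0=\chi_0$, and $\varphi_k=\chi_k-\chi_{k-1}$ for $k\ge1$. Let $V_k$ be the sum of the eigenspaces in $V$ on which $\varphi_k\ne0$. It consists of harmonics of degree $\asymp1/h_k$. Put
$$\al_k=\frac{\dim V_k}N,\qquad t_n=\sum_k\al_kR^{-|n-k|/8}.$$
Then $\sum_k\al_k+\sum_nt_n\lesssim\al$ and $\al_k\le t_k\le R^{|n-k|/8}t_n$. We ignore those $k$ for which $V_k=0$.

By \eqref{2.1} and Lemma \ref{lem2.6}(i), the operators $\varphi_k$, $\chi_k$, $h_kX_a|_{V_k}$ and $h_k^{-1}X_a\Lambda^{-2}|_{V_k}$ have norm $\lesssim R^{\eta(n-k)_+}$ at level $n$. Since $\Lambda^2=-\sum X_a^2$, we have in particular
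\begin{equation}\label{5.1}
\|\varphi_kf\|_n\lesssim R^{n-k}\max_a\|h_nX_af\|_n,\qquad k\ge n.
\end{equation}

Let $K^k_{n,y}$ be the reproducing kernel of $(V_k,\|\cdot\|_n)$ at $y$, and put $g_{n,y}=g_n[\delta_y\chi_n]$. Condition $(E_n)$ now requires that, for all $y$ and $a$,
\begin{gather}
\Big|\int f\,\overline{K^k_{n,y}}\,d\Delta_n\Big|\le\al_k^{1/2}R^{-(k-n)/16}\gamma_n(y)\|f\|_n,\qquad f\in V_k,\ k>n,\label{5.2}\\
\Big|\int f\,\overline{g_{n,y}}\,d\Delta_n\Big|+\Big|\int(h_nX_af)\,\overline{g_{n,y}}\,d\Delta_n\Big|\le t_n^{1/2}\gamma_n(y)\|f\|_n,\qquad f\in V,\label{5.3}\\
\Big|\int|g_{n,y}|^2d\Delta_n\Big|\le t_n\gamma_n(y)^2.\label{5.4}
\end{gather}
From now on we assume $(E_i)$ for all $i<n$, and we write $h=h_n$.

\begin{lem}\label{lem5.1}
For $f\in V_k$ we have
\begin{gather}
|f(y)|\lesssim\al_k^{1/2}R^{\eta(n-k)_+}\gamma_n(y)\|f\|_n,\label{5.5}\\
h^{-m}\int_{B_{n,j}}|f|^2\lesssim\al_kR^{-(k-n)/4}\|f\|_n^2\qquad\text{if }k>n.\label{5.6}
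\end{gather}
\end{lem}

\begin{proof}
By (A3) and the addition formula, $\|K^k_{0,y}\|_0^2\lesssim\al_k$. For $i<\min\{k,n\}$, \eqref{2.3} and \eqref{5.2} give
$$\|K^k_{i+1,y}\|_{i+1}\le\|K^k_{i,y}\|_i+c\al_k^{1/2}R^{-(k-i)/16}\gamma_n(y).$$
We sum over $i$, and use Lemma \ref{lem2.6}(i) if $k<n$. This proves \eqref{5.5}. Applying \eqref{2.3} once more, we get
\begin{equation}\label{5.7}
|K^k_{i,y}(y')-K^k_{0,y}(y')|\lesssim\al_kR^{-(k-i)/16},\qquad y,y'\in B_{n,j},\quad i\le n<k.
\end{equation}

Let $q_i$ be the Hilbert-Schmidt norm of the form $h^{-m}\int_{B_{n,j}}|f|^2$ on $(V_k,\|\cdot\|_i)$, so that
$$q_i^2=h^{-2m}\iint_{B_{n,j}\times B_{n,j}}|K^k_{i,y}(y')|^2\,dy\,dy'.$$
By (A3), $q_0$ is comparable to the same quantity for the norm $(N\int_G|f|^2)^{1/2}$. The normalized zonal harmonic of degree $\ell$ is $\lesssim(\ell\sin\theta)^{-1/2}$ at the angle $\theta$ (see \cite[Theorem 7.32.2]{Sz}). Since $d\ge2$, the mean of $1/\sin\theta$ over pairs of points in a cap of radius $\asymp h$ is $\lesssim1/h$. Hence $q_0\lesssim\al_kR^{-(k-n)/2}$.

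Take $i=\max\{0,k-8(k-n)\}$. By \eqref{5.7}, also $q_i\lesssim\al_kR^{-(k-n)/2}$. Passing from level $i$ to level $n$ costs a factor $\lesssim R^{14\eta(k-n)}\le R^{(k-n)/4}$. This proves \eqref{5.6}.
\end{proof}

\begin{lem}\label{lem5.2}
The vector $g=g_{n,y}$ satisfies $\|g\|_n\lesssim\al^{1/2}\gamma_n(y)$ and
\begin{equation}\label{5.8}
\|hX_ag\|_n\lesssim t_n^{1/2}\gamma_n(y),\qquad\|\varphi_kg\|_n\lesssim R^{|n-k|/8}t_n^{1/2}\gamma_n(y).
\end{equation}
\end{lem}

\begin{proof}
We omit the factors $\gamma_n(y)$. Write $g=\sum_{i\le n}u_i$, where $u_0=g_{0,y}$ and $u_i=g_{i,y}-g_{i-1,y}$. By \eqref{2.3}, $u_i$ is the Riesz vector at level $i$ of
$$f\mapsto\varphi_if(y)-\int f\,\overline{g_{i-1,y}}\,d\Delta_{i-1},$$
where the integral is absent for $i=0$. So \eqref{5.5}, \eqref{5.3} and Lemma \ref{lem2.6}(iii) give
$$\|u_i\|_i+\|h_iX_au_i\|_i\lesssim t_i^{1/2}\le R^{(n-i)/16}t_n^{1/2}.$$
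Passing to level $n$ and summing, we obtain the first bound in \eqref{5.8}. For the second we use $\|\varphi_ku_i\|_i\lesssim R^{\eta(i-k)}t_i^{1/2}$ when $i\ge k$, and \eqref{5.1} when $i<k$.

By \eqref{2.3}, \eqref{5.3} and \eqref{5.4}, we have $\|\delta_y\chi_{i-1}\|_i^2\le\|\delta_y\chi_{i-1}\|_{i-1}^2+ct_i$. By \eqref{5.5} and \eqref{5.8} at level $i$,
$$\|\delta_y\chi_i\|_i^2\le\|\delta_y\chi_{i-1}\|_i^2+2|\varphi_ig_{i,y}(y)|\le\|\delta_y\chi_{i-1}\|_i^2+ct_i.$$
Since $\sum_it_i\lesssim\al$, the bound for $\|g\|_n$ follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem3.1} for $d\ge2$]
All norms and adjoints are taken at level $n$. For $k\ge i>n$, Lemma \ref{lem2.6}(iii) and \eqref{5.1} give $\|\varphi_k\varphi_i^*\|\lesssim R^{i-k}$. By Schur's test, $\sum_{k>n}\|\varphi_kf\|^2\lesssim\|f\|^2$. Part (i) now follows from $f=\chi_nf+\sum_{k>n}\varphi_kf$, Lemma \ref{lem5.2} and \eqref{5.5}.

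For (ii), let $\Pi_k$ be the orthogonal projection onto $V_k$. We use three kinds of test families:
\begin{align}
f&\mapsto\al_k^{-1/2}R^{(k-n)/16}\int(\Pi_kf)\,\overline{K^k_{n,y}}\,d\tau,\qquad k>n,\label{5.9}\\
f&\mapsto t_n^{-1/2}R^{-|n-k|/4}\int(\Pi_kf)\,\overline{g_{n,y}}\,d\tau,\qquad k\ge0,\label{5.10}\\
f&\mapsto t_n^{-1/2}\int f\,\overline{hX_ag_{n,y}}\,d\tau,\qquad1\le a\le m.\label{5.11}
\end{align}
By \eqref{2.1}, property \eqref{2.5} holds with $h'=h_k$ for \eqref{5.9}, and with $h'=h$ for the others.

Consider \eqref{5.9}. Let $(\tau_j^l)_l$ be an orthonormal basis of the $j$-th component of $\MM_n$. The Sobolev inequality gives $\sum_l|\tau_j^l(x)|^2\lesssim1$. By \eqref{5.6}, the functional $f\mapsto h^{-m}\int(\Pi_kf)\overline{K^k_{n,y}}\tau_j^l$ has squared norm
$$\lesssim\al_kR^{-(k-n)/4}h^{-m}\int|K^k_{n,y}\tau_j^l|^2.$$
Summing over $l$ and $j$, we can take $\varepsilon=\al_kR^{-(k-n)/8}$. Lemma \ref{lem2.8} with $A=B=\Pi_k$ and \eqref{5.5} give $\Omega=R^{(k-n)/8}$. Thus $\varepsilon^{8m+1}\Omega(h/h_k)^m\le\al_k$.

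For \eqref{5.10}, Lemma \ref{lem2.8} with $A=\Pi_k$ and $B=\chi_n^*$, together with \eqref{5.5} and Lemma \ref{lem5.2}, gives $\varepsilon=\al$ and $\Omega=R^{-|n-k|/4}$.

For \eqref{5.11}, take $A=I$ and $B=hX_a\chi_n^*$. Part (i) and \eqref{5.8} give $\varepsilon=\al$. By Lemma \ref{lem2.6}(iii), $\|h^2X_bX_a\chi_n^*\|\lesssim1$. Hence $\|\varphi_kB\|\lesssim R^{-(1-\eta)|n-k|}$ for all $k$. By \eqref{5.5} we get $[B]\lesssim t_n^{1/2}$, so we can take $\Omega=1$.

Thus Lemma \ref{lem2.7} applies. Let $\KK$ be the set it provides, with $\epsilon_0=\epsilon_0(d)$ small, and let $\Delta_n$ be controlled by $\KK$. Since $\Delta_n=-\sum_ahX_a\Delta^a$, condition \eqref{5.2} is immediate. Write $g=g_{n,y}$. We claim that for $\tau=\Delta^b$ and for $\tau=\Delta_n$,
\begin{equation}\label{5.12}
\Big|\int(hX_af)\bar g\,d\tau\Big|\lesssim\epsilon_0t_n^{1/2}\gamma_n(y)\Big(\|f-\chi_nf\|+\sum_kR^{-|n-k|/2}\|\varphi_kf\|\Big).
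\end{equation}
For the parts $\varphi_kf$ with $k\le n$ this follows from \eqref{5.10}. For the remaining part $f-\chi_nf$ we integrate by parts and obtain
$$-\int(f-\chi_nf)\,\overline{hX_ag}\,d\tau-\sum_{k>n}\int(\varphi_kf)\bar g\,d(hX_a\tau).$$
The first term is bounded by means of \eqref{5.11}. In the others, write $\varphi_kf=R^{n-k}\sum_bhX_bf_b$ with $f_b\in V_k$ and $\|f_b\|\lesssim\|\varphi_kf\|$. Integrate by parts again, and use \eqref{5.10} and \eqref{5.11}. This proves \eqref{5.12}.

Finally, \eqref{2.4} gives
$$\int f\bar g\,d\Delta_n=\sum_a\int\big((hX_af)\bar g+f\,\overline{hX_ag}\big)\,d\Delta^a.$$
So \eqref{5.3} follows from \eqref{5.11} and \eqref{5.12}. For $f=g$ the right side equals $2\operatorname{Re}\sum_a\int(hX_ag)\bar g\,d\Delta^a$. In this case the bracket in \eqref{5.12} is $\lesssim t_n^{1/2}\gamma_n(y)$, by \eqref{5.8} and \eqref{5.1}. This gives \eqref{5.4}, and completes the proof.
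\end{proof}

\end{document}
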